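\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\mi}{\mathrm{i}}
\newcommand{\veps}{\varepsilon}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bone}{\mathbf{1}}

\begin{document}

\title{Online convolution in optimal time,\\ with an application to wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Time stepping for wave equations with memory requires the online evaluation of a convolution: each output is needed before the next input is known. For $N$ steps and general weights the classical algorithm takes $O(N\log^2N)$ operations, and the best previous bound is $N\log N\exp(O(\sqrt{\log\log N}))$. We prove that $O(N\log N)$ operations on words of $O(\log N)$ bits suffice. This matches a known lower bound. The bit complexity is determined up to a factor $2^{O(\log^*N)}$. For convolution quadrature based on dissipative Runge--Kutta methods the cost drops to $O(N\log\log N)$ word operations for every hyperbolic kernel, whether or not it has a sectorial tail.
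\end{abstract}

\noindent\textbf{Key words.} online convolution, convolution quadrature, wave equations, fast algorithms, relaxed multiplication, lower bounds.

\smallskip
\noindent\textbf{AMS subject classifications.} 65R20, 65Y20, 65T50, 65M38, 68Q25

\section{Introduction}
Retarded boundary integral equations, non-reflecting boundary conditions and Volterra equations all lead, after discretization with a constant time step, to sums
\begin{equation}\label{eq:conv}
u_t=\sum_{j<t}\omega_{t-j}\,g_j,\qquad t=0,\dots,N-1 .
\end{equation}
If the data $g_j$ are known in advance, the FFT gives these sums in $O(N\log N)$ operations. In a time-stepping code they are not known: $g_t$ is found from $u_t$, for example through a nonlinear equation or an interior solver. The convolution must then be evaluated \emph{online}. The standard method, due to Fischer and Stockmeyer \cite{FS} and to Hairer, Lubich and Schlichte \cite{HLS}, applies the FFT to all dyadic blocks and costs $O(N\log^2N)$; see \cite{Ban10} for wave equations. To our knowledge the best bound for general weights is van der Hoeven's \cite{vdH07,vdH14},
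\[
N\log N\,\exp\bigl(O(\sqrt{\log\log N})\bigr).
\]
Clifford and Jalsenius \cite{CJ} proved a lower bound of order $N\log N$.

Numerical analysts have avoided this problem by using properties of the kernel. For sectorial transfer functions, oblivious quadrature \cite{LubS,SchLoLu06} reaches accuracy $\veps$ in $O(N\log N\log\frac1\veps)$ operations with logarithmic memory. For asymptotically smooth kernels the cost at fixed accuracy is linear in $N$ \cite{DES}. Banjai, L\'opez-Fern\'andez and Sch\"adle \cite{BLS} extended oblivious quadrature to the smooth tail of the two-dimensional and of the damped wave kernel. A sum-of-exponentials treatment of the two-dimensional tail is also part of the recent method \cite{AGB}. In \cite{BLS} the weights up to the crossing time of the scatterer are still left to a general algorithm. For a hyperbolic kernel without a smooth tail this applies to all the weights.

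In this paper we determine the cost of \eqref{eq:conv} when no such structure is available. The results are the following.
\begin{itemize}
\item For arbitrary integer weights and data of $O(\log N)$ bits, \eqref{eq:conv} can be evaluated online and exactly in $O(N\log N)$ word operations (Theorem~\ref{thm:word}). This is optimal. It remains true if the weights arrive online too. In particular, two $n$-bit integers can be multiplied online in $O(n)$ word operations.
\item Boolean circuits for the same problem need $\Omega(N\log^2N)$ gates, and $N\log^2N\,2^{O(\log^*N)}$ gates suffice (Theorem~\ref{thm:bit}). With real arithmetic alone, accuracy $\veps$ is reached in $N\log N\exp(O(\sqrt{\log\log\log(N/\veps)}))$ operations (Theorem~\ref{thm:arith}).
\item For the Runge--Kutta methods of \cite{BLS} and \emph{every} polynomially bounded transfer function, accuracy $N^{-\gamma}$ is reached in $O(N\log\log N)$ word operations or $N(\log\log N)^{1+o(1)}$ arithmetic operations (Theorem~\ref{thm:cq}). At this accuracy the bound of \cite{BLS} is $O(N\log^2N)$.
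\end{itemize}

The main idea is never to recompute the Fourier transform of a long block. We obtain it from the oversampled transforms of its sub-blocks by local interpolation in frequency, and we carry out the interpolation by very short FFTs. Working with transformed blocks and a large branching factor goes back to \cite{vdH07}, where every nested use of this device doubles the amount of data. Interpolation keeps the oversampling factor the same on all levels. Interpolating between levels is familiar from butterfly and plane-wave algorithms \cite{MB,ESM}, and interpolating an oversampled spectrum from the non-uniform FFT \cite{DR}. Approximate resampling was used for exact offline multiplication in \cite{HvdH}.

All operation counts are totals over the $N$ steps. The algorithms are not oblivious: for the kernels of \cite{BLS}, the method given there needs less memory and fewer evaluations of the transfer function. We make no claim about practical crossover points. We also do not obtain $O(N\log N)$ for exact evaluation by arithmetic operations alone.

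The next section fixes the problem and the models of computation. Section~\ref{sec:rk} recalls Runge--Kutta convolution quadrature. The algorithm, its analysis and the lower bound are in Section~\ref{sec:main}, and the application to convolution quadrature is in Section~\ref{sec:appl}. The appendix proves an interpolation estimate.

\section{The abstract setting}\label{sec:setting}
Let $2\le n\le N$ and let weights $\omega_1,\dots,\omega_n$ be given, all other weights being zero. For $t=0,\dots,N-1$ in turn, an \emph{online algorithm} writes $u_t$ and only then reads $g_t$. A term $\omega_0g_t$ can be added afterwards. All work on the weights is counted. Our error bounds hold for all data, so $g_t$ may depend on the earlier outputs. Matrix-valued weights are treated entry by entry.

We call the case $N=n$ an \emph{instance of length $n$}. The general problem reduces to $\lceil N/n\rceil$ instances of length $2n$: cut the data into blocks of length $n$, append $n$ zeros to each block, and add the results. At most two instances are active at any time.

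Put $\ell=\lceil\log_2N\rceil$. We use three models of computation.
\begin{itemize}
\item[(A)] Straight-line programs of exact real arithmetic operations. Constants that depend neither on the weights nor on the data are free.
\item[(W)] A random access machine with words of $\Theta(\ell)$ bits and unit cost for addition, subtraction, multiplication, integer division, comparison and indirect addressing. The construction of all constants and tables is counted.
\item[(B)] Boolean circuits of fan-in two in which no path leads from a bit of $g_j$ to a bit of $u_t$ if $j\ge t$.
\end{itemize}
Iterated logarithms are understood to be at least one, and $\log^*N$ is the number of times the logarithm must be applied to bring $N$ below one. In upper bounds we may assume that $N$ is large.

We quote three results. First, by \cite{vdH07}, an instance of length $n$ over $\bC$ can be solved exactly in model (A) with at most $nq(n)$ operations, where
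\begin{equation}\label{eq:q}
q(n)=C\log n\,\exp\bigl(2\sqrt{\log2\,\log\log n}\bigr).
\end{equation}
Second, two $n$-bit integers can be multiplied offline by a circuit with $O(n\log n)$ gates \cite{HvdH}. Third, in the cell-probe model with $w$-bit cells, online convolution of $\delta$-bit numbers with $n$ fixed weights needs $\Omega(\frac\delta w\log n)$ amortized probes per step in the worst case \cite{CJ}. For $\delta=\Theta(\ell)$ this gives the lower bound $\Omega(N\log n)$ in model (W).

\section{Runge--Kutta convolution quadrature}\label{sec:rk}
Convolution quadrature \cite{Lub94} produces the weights in \eqref{eq:conv} from a transfer function $K(\lambda)$, analytic for $\Re\lambda>0$, and a step size $h$. Write $K_h(z)=K(z/h)$. For the trapezoidal rule the weights are the Taylor coefficients of $K_h(2(1-\zeta)/(1+\zeta))$. The inner map takes the unit disc conformally onto the half-plane. Hence every finite sequence of weights comes from a bounded transfer function, and the general problem of Section~\ref{sec:setting} does occur.

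The methods used in \cite{BLS} are more special. Let $\bA$ and $\mathbf b$ be the coefficient matrix and the weight vector of a Runge--Kutta method, let $\bone=(1,\dots,1)^T$, and let $r(z)=1+z\mathbf b^T(I-z\bA)^{-1}\bone$ be the stability function.

\begin{assumption}\label{as:rk}
The method is $A$-stable and has order at least one. Further, $|r(\mi y)|<1$ for real $y\ne0$, $r(\infty)=0$, and the eigenvalues of $\bA$ have positive real part.
\end{assumption}

The Radau IIA and Lobatto IIIC methods have these properties. About the transfer function we assume only that, for some fixed $\mu\ge0$,
\begin{equation}\label{eq:K}
|K_h(z)|\le(1+|z|)^\mu\qquad\text{for }\Re z\ge1/N .
\end{equation}
The usual polynomial bounds for hyperbolic problems give \eqref{eq:K} after division of $K$ by a power of $N$, provided that $h$ and $1/h$ are bounded by powers of $N$. The weight matrices are defined by
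\[
\bW(\zeta)=\sum_{j\ge0}\bW_j\zeta^j=K_h\Bigl(\bigl(\bA+\tfrac{\zeta}{1-\zeta}\bone\mathbf b^T\bigr)^{-1}\Bigr),\qquad|\zeta|<1 .
\]
By Cauchy's formula and \cite[Lemma~2.4]{LubO93}, for $j\ge j_0:=\lceil\mu\rceil+2$,
\begin{equation}\label{eq:Wj}
\bW_j=\frac1{2\pi}\int_{\mathbb R}K_h(z)\,r(z)^{j-1}(I-z\bA)^{-1}\bone\mathbf b^T(I-z\bA)^{-1}\,dy,\qquad z=\tfrac1N+\mi y .
\end{equation}
The effect of numerical dissipation on the weights has been studied for particular wave kernels in \cite{Ban10,BanK}. We need the following general statement.

\begin{lemma}\label{lem:smooth}
There are an integer $\nu\ge1$ and a constant $C$, depending only on the method and on $\mu$, with the following property. Let $\omega_j$ be a fixed entry of $\bW_j$. Then $|\omega_j|\le Ce^{Cj/N}$ for all $j$. If $L\ge C$, $C\le m\le N/C$ and $n_1=L^2m^{2\nu}$, then
\[
|\omega_j-f(j)|\le Ce^{-L}\quad\text{for }n_1/2\le j\le4N,\qquad f(t)=\int e^{t\kappa}\,d\sigma(\kappa),
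\]
where $\sigma$ is a complex measure of total variation at most $C$, supported in the set where $|\kappa|\le1/(3m)$ and $\Re\kappa\le C/N$.
\end{lemma}
\begin{proof}
The rational function $1-|r(\mi y)|^2$ is positive for $y\ne0$, tends to one at infinity and has a zero of some finite order $2\nu$ at the origin. Since $r'$ is bounded near the imaginary axis,
\[
|r(\tfrac1N+\mi y)|\le\exp\bigl(-c\min(|y|,1)^{2\nu}+C/N\bigr)
\]
with $c>0$. By \eqref{eq:K}, \eqref{eq:Wj} and $r(z)=O(1/z)$ we have $\omega_j=\int\phi(y)r(z)^{j-j_0}dy$ for $j\ge j_0$, with $\int|\phi|\le C$. This gives the first bound. For $j<j_0$ it follows from Cauchy's formula on a fixed contour around the spectrum of $\bA^{-1}$.

For $n_1/2\le j\le4N$ the region $|y|>1/(4m)$ contributes at most $C\exp(-cn_1(4m)^{-2\nu}/4)\le Ce^{-L}$. In the remaining region $\kappa=\log r(z)=z+O(z^2)$ satisfies $|\kappa|\le1/(3m)$ and $\Re\kappa\le C/N$. Take for $\sigma$ the image of $\phi(y)r(z)^{-j_0}dy$ on that region under $y\mapsto\kappa$.
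\end{proof}

\section{Efficient merging of block spectra}\label{sec:main}
In this section the weights are arbitrary. Let $B,L\ge2$ be powers of two. Denote by $c_k$, $-L<k\le L$, the Lagrange basis polynomials for the integer nodes $-L+1,\dots,L$, and put
\[
\Lambda=2L^2,\qquad\eta=(\pi/4)^{2L}.
\]
Lemma~\ref{lem:interp} in the appendix shows that, for $0\le v\le1$,
\begin{equation}\label{eq:interp}
\sum_k|c_k(v)|\le\Lambda,\qquad\Bigl|f(v)-\sum_kc_k(v)f(k)\Bigr|\le4^{-L}\max_{[-L,L]}|f^{(2L)}| .
\end{equation}

Let $m$ be a power of two. The \emph{spectrum} of a block $g\in\bC^m$ is $F_mg\in\bC^{4m}$, where
\[
(F_m)_{a,s}=e^{-2\pi\mi as/(4m)},\qquad0\le a<4m,\quad0\le s<m .
\]
We define a matrix $M_m$ that \emph{merges} the spectra $X=(X_0,\dots,X_{B-1})$ of $B$ consecutive blocks. For $l=Ba+v$ with $0\le a<4m$ and $0\le v<B$, set
\begin{equation}\label{eq:merge}
(M_mX)(l)=\sum_{i=0}^{B-1}e^{-2\pi\mi il/(4B)}\sum_kc_k(v/B)\,X_i(a+k),
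\end{equation}
where $a+k$ is taken modulo $4m$. Multiplication by the adjoint $M_m^*$ is called a \emph{split}. We write $|\cdot|_{\max}$ for the largest modulus of the entries of a matrix.

\begin{proposition}\label{prop:merge}
For every $4m\times m$ matrix $G$,
\[
|M_m(I_B\otimes G)-F_{Bm}|_{\max}\le\eta+\Lambda\,|G-F_m|_{\max}.
\]
Both $M_m$ and $M_m^*$ have norm at most $B\Lambda$ in $\ell^\infty$. Each can be applied by discrete Fourier transforms and convolutions of length $O(B+L)$, in $O(Bm\log(BL))$ arithmetic operations.
\end{proposition}
\begin{proof}
The entry of $F_{Bm}$ in row $l=Ba+v$ and column $im+s$ is
\[
e^{-2\pi\mi il/(4B)}f(v/B),\qquad f(x)=e^{-2\pi\mi s(a+x)/(4m)} .
\]
The same entry of $M_m(I_B\otimes F_m)$ is obtained by replacing $f(v/B)$ with $\sum_kc_k(v/B)f(k)$. Since $|f^{(2L)}|\le(\pi/2)^{2L}$, the difference is at most $\eta$ by \eqref{eq:interp}. A column of $I_B\otimes G$ meets only one of the $B$ blocks. Replacing $F_m$ by $G$ therefore changes an entry by at most $\Lambda|G-F_m|_{\max}$. All absolute row and column sums in \eqref{eq:merge} are at most $B\Lambda$.

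To apply $M_m$, first compute
\[
Y(a,p)=\sum_{i=0}^{B-1}e^{-2\pi\mi ip/(4B)}X_i(a),\qquad0\le a<4m,\quad0\le p<4B,
\]
by $4m$ FFTs of length $4B$. Then
\[
(M_mX)(Ba+v)=\sum_kc_k(v/B)\,Y(a+k,p),\qquad p=(Ba+v)\bmod4B .
\]
Here $v=p\bmod B$. For each of the $4B$ values of $p$, the required numbers are thus among the entries of a cyclic convolution of $Y(\cdot,p)$ with one filter of $2L$ coefficients. If $m\ge L$, we cut this convolution into $O(m/L)$ overlapping pieces and use FFTs of length $4L$. If $m<L$, we wrap the filter modulo $4m$ and use FFTs of length $4m$. In both cases the cost is $O(m\log L)$ for each $p$. The adjoints of these steps are steps of the same kind.
\end{proof}

The interaction between two blocks is diagonal in terms of spectra. For $i\ge1$ let $D_{m,i}$ be the diagonal matrix with entries
\[
D_{m,i}(a)=\frac1{4m}\sum_{|e|<m}\omega_{im+e}\,e^{-2\pi\mi ae/(4m)},\qquad0\le a<4m .
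\]
Orthogonality of the roots of unity gives
\begin{equation}\label{eq:diag}
(F_m^*D_{m,i}F_m)_{s,s'}=\omega_{im+s-s'},\qquad\sum_a|D_{m,i}(a)|\le\|\omega\|_1 .
\end{equation}

\subsection{The fast algorithm}
Consider an instance of length $n$, and let $J$ be the least integer with $B^J\ge n$. A block of level $j$ is an interval of time steps $[aB^j,(a+1)B^j)$. The following procedure runs through one block of level $j$. Its argument $Z\in\bC^{4B^j}$ encodes the influence of all earlier data on this block. It returns an approximate spectrum of the data in the block.

\medskip
\noindent\textbf{Procedure} $\mathrm{Advance}(j,Z)$.
\begin{enumerate}
\item If $j=0$, write $F_1^*Z$ as the next output, read the next datum $g_t$, and return $F_1g_t$.
\item Otherwise put $m=B^{j-1}$ and split: $(Z_0,\dots,Z_{B-1})=M_m^*Z$.
\item For $i=0,\dots,B-1$ compute
\begin{equation}\label{eq:short}
X_i=\mathrm{Advance}\Bigl(j-1,\;Z_i+\sum_{i'<i}D_{m,i-i'}X_{i'}\Bigr).
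\end{equation}
\item Return the merged spectrum $M_m(X_0,\dots,X_{B-1})$.
\end{enumerate}

The algorithm is the call $\mathrm{Advance}(J,0)$. In this top call we omit the split and the merge, and we stop the loop after $\lceil n/B^{J-1}\rceil$ blocks. Data beyond the end of the instance are taken to be zero.

Since the matrices $D_{m,i}$ are diagonal, the sums in \eqref{eq:short} form $4m$ independent scalar online convolutions of length at most $B$ in the index $i$. We call them the \emph{short convolutions} and solve them exactly, side by side. The algorithm is online by construction.

\begin{proposition}\label{prop:alg}
If $\eta\Lambda^{J-1}\le1$, every output of the algorithm has error at most
\[
3\eta\Lambda^{J-1}\|\omega\|_1\|g\|_1 .
\]
If the short convolutions cost at most $Q$ per step, the total cost is
\[
O\bigl(n\log n+nJ(\log(BL)+Q)\bigr).
\]
\end{proposition}
\begin{proof}
Put $G_1=F_1$ and $G_{Bm}=M_m(I_B\otimes G_m)$. Let $H_0=0$. For $j\ge1$ and $m=B^{j-1}$, let $H_j$ be the $B\times B$ block lower triangular matrix with diagonal blocks $H_{j-1}$ and with the block $G_m^*D_{m,i-i'}G_m$ in position $(i,i')$, $i>i'$.

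We claim that, on a block with data $g$, the call $\mathrm{Advance}(j,Z)$ returns $G_{B^j}g$ and writes $G_{B^j}^*Z+H_jg$. This is clear for $j=0$. It follows by induction from \eqref{eq:short} and the identity $G_{Bm}^*=(I_B\otimes G_m^*)M_m^*$. So the algorithm applies $H_J$ to the data.

If every $G_m$ were replaced by $F_m$, then $H_J$ would be the matrix of \eqref{eq:conv}, by \eqref{eq:diag}. For $j\le J-1$, Proposition~\ref{prop:merge} gives
\[
|G_{B^j}-F_{B^j}|_{\max}\le\eta(1+\Lambda+\dots+\Lambda^{j-1})\le\theta:=\eta\Lambda^{J-1}.
\]
Each entry of $H_J$ below the diagonal belongs to exactly one block $G_m^*D_{m,i}G_m$. By \eqref{eq:diag} its error is at most $(2\theta+\theta^2)\|\omega\|_1\le3\theta\|\omega\|_1$. This proves the error bound.

The matrices $D_{m,i}$ of one level are found by FFTs in $O(\min(Bm,n)\log n)$ operations. The sum over the levels is $O(n\log n)$. On each level the blocks that are visited have total length at most $2n$. Their merges and splits cost $O(n\log(BL))$, and the short convolutions make $O(n)$ steps in all.
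\end{proof}

\subsection{A first choice of parameters}
\begin{theorem}\label{thm:arith}
Let $0<\veps<1$. In model \textup{(A)}, for arbitrary complex weights and data, the sums \eqref{eq:conv} can be evaluated online with error at most $\veps\|\omega\|_1\|g\|_1$ in
\[
N\log N\,\exp\bigl(O(\sqrt{\log\log\log(N/\veps)})\bigr)
\]
operations.
\end{theorem}
\begin{proof}
Let $L\ge2$ be the least power of two with $3\eta N^3\le\veps$, so that $L=O(\log(N/\veps))$. If $N\le L$, use \eqref{eq:q} directly. Otherwise apply Proposition~\ref{prop:alg} with $n=N$, $B=L$ and $Q=q(L)$. Then $\Lambda^{J-1}\le L^{3(J-1)}\le N^3$, which gives the error bound. Since $J\le2\log N/\log L$, the cost is $O(N\log N\,q(L)/\log L)$.
\end{proof}

If the short convolutions are solved by the simpler method of \cite{FS,HLS}, the same proof gives $O(N\log N\log\log(N/\veps))$.

\subsection{Optimal choice for word operations}
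From now on $B$ is the power of two in $[\sqrt\ell,2\sqrt\ell)$. We first show that $O(\ell)$ bits of precision give exact results.

\begin{lemma}\label{lem:round}
Fix $\gamma$, and consider an instance of length at most $2N$ whose weights and data are integers of modulus at most $N^\gamma$. There are $L=O(\ell)$ and $P=O(\ell)$ with the following property. Perturb by at most $2^{-P}$ the entries of the matrices $D_{m,i}$ and of the results of all merges, splits and short convolutions. Then all these quantities are $N^{O(1)}$, and every output has error less than $1/2$.
\end{lemma}
\begin{proof}
Take $L\in[C_1\ell,2C_1\ell)$. For fixed $C_1$ and large $N$ we have $\Lambda\le B^5$, and hence $\Lambda^{J-1}\le(2N)^5$. For $C_1$ large enough in terms of $\gamma$, the error in Proposition~\ref{prop:alg} is less than $1/4$.

The value returned by $\mathrm{Advance}$ does not depend on its argument $Z$. So every chain of dependencies passes through at most $J$ merges, then one short convolution, and then at most $J$ splits. In the maximum norm, a merge or a split amplifies values and perturbations by at most $B\Lambda\le B^6$. A short convolution amplifies them by at most $B(1+\|\omega\|_1)$. A perturbation of $D_{m,i}$ acts as a perturbation of a short convolution, multiplied by the size of its data. Since $B^J\le2NB$, all values are $N^{O(1)}$ and the perturbations change an output by at most $N^{O(1)}2^{-P}$. The exponents do not depend on $P$, so a suitable $P=O(\ell)$ makes this less than $1/4$.
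\end{proof}

The short convolutions are so short that they can be done by table look-up, in the spirit of \cite{ADKF,Sch80}. The point of the next lemma is that the necessary rearrangement of the data costs only $O(1)$ per step and dyadic level.

\begin{lemma}\label{lem:short}
Fix $C_2$. In model \textup{(W)}, after a set-up time $o(N)$, every instance of length $b$, $2\le b\le B$, with integers of at most $C_2\ell$ bits can be solved exactly in time $O(b\log b)$ with $O(b)$ words of memory.
\end{lemma}
\begin{proof}
We may assume that $b$ is a power of two. Take all primes up to $C_3\ell$. By Chebyshev's estimates there are $O(\ell/\log\ell)$ of them, and for $C_3$ large their product $\Pi$ exceeds twice the modulus of any input or output. A residue occupies $\beta=O(\log\ell)$ bits. Let $k$ be the largest power of two with $k\beta\le\ell/8$. For large $N$ we have $k\ge B$. Divide the primes into $O(1)$ groups of $k$, filling the last group with dummy moduli. The residues of an integer modulo one group form a \emph{row} of at most $\ell/8$ bits.

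All tables below are indexed by at most $3\ell/8+O(\log\ell)$ bits. There are $\ell^{O(1)}$ of them, and each entry can be computed in time $\ell^{O(1)}$. The set-up time is therefore $o(N)$.

An integer is converted to its rows in time $O(1)$. We cut its representative modulo $\Pi$ into $O(1)$ pieces of $\ell/8$ bits, look up the rows of each piece, and add rows by look-up. Conversely, we look up the contribution of each row to the Chinese remainder formula and add these $O(1)$ numbers modulo $\Pi$. It remains to treat one group; the groups are run side by side.

Let $m\le b$ be a power of two, and divide the group into $m$ consecutive parts of $k/m$ primes. The \emph{layout} of a vector of length $m$ consists of $m$ words. Word number $a$ contains the residues of all $m$ entries modulo the primes of part $a$. This is again $k$ residues, and for $m=1$ the layout is the row. For $2m\le b$, each of the following operations takes $O(m)$ look-ups.
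\begin{itemize}
\item \emph{Concatenation} of two vectors of length $m$, and its inverse. Words $2a$ and $2a+1$ of the long vector are a rearrangement of the words number $a$ of the two short vectors.
\item \emph{Addition} of two vectors of length $m$, word by word.
\item \emph{Multiplication} by $T_m=(\omega_{m+s-s'})_{0\le s,s'<m}$. Word $a$ of $T_mg$ is determined by the words number $a$ of the three vectors $g$, $(0,\omega_1,\dots,\omega_{m-1})$ and $(\omega_m,\dots,\omega_{2m-1})$.
\end{itemize}
The layouts of the weight vectors are prepared by concatenation in time $O(b\log b)$.

Now proceed recursively. A block of length $2m$ receives the layout of the contribution $Z$ of all earlier data. Cut $Z$ into halves $Z'$ and $Z''$. Process the first half of the block with $Z'$, which returns the layout of its data $g'$. Process the second half with $Z''+T_mg'$, which returns the layout of $g''$. Return the concatenation of $g'$ and $g''$. A block of length one writes $Z$ and reads a datum. Starting with $Z=0$, this evaluates \eqref{eq:conv} online. Each of the $\log_2b$ levels costs $O(b)$, and the active blocks occupy $O(b)$ words.
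\end{proof}

Together with Proposition~\ref{prop:alg}, the two lemmas give the main result.

\begin{theorem}\label{thm:word}
Fix $\gamma$, and let $2\le n\le N$. Let the weights $\omega_1,\dots,\omega_n$ and the data be integers of modulus at most $N^\gamma$. In model \textup{(W)} the sums \eqref{eq:conv} can be evaluated online and exactly in time $O(N\log n)$ with $O(N)$ words of memory.
\end{theorem}
\begin{proof}
We show that, after a set-up time $O(N)$, an instance of length $n'\le2N$ costs $O(n'\log n')$. The theorem then follows from the reduction in Section~\ref{sec:setting}. For $n'\le B$ the claim is Lemma~\ref{lem:short}.

For $n'>B$ we run the fast algorithm with the parameters of Lemma~\ref{lem:round} and round the real parts of the outputs to integers. We use fixed-point numbers of $O(\ell)$ bits, so that an arithmetic operation costs $O(1)$. An FFT of length $O(N)$ has depth $O(\ell)$ and amplifies rounding errors by $N^{O(1)}$. Thus $O(\ell)$ guard bits give the accuracy $2^{-P}$ required in Lemma~\ref{lem:round}. The set-up consists of the tables, the transformed filters and $O(N)$ roots of unity. The filters take time $\ell^{O(1)}$, and the roots are obtained by successive multiplication.

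A short convolution of complex fixed-point numbers amounts to four integer instances, which we solve by Lemma~\ref{lem:short}. Hence $Q=O(\log B)$. Also $\log(BL)=O(\log B)$ and $J=O(\log n'/\log B)$. By Proposition~\ref{prop:alg} the time is $O(n'\log n')$. The memory used on the level with sub-blocks of length $m$ is $O(\min(Bm,n'))$, and the sum over the levels is $O(n')$.
\end{proof}

By the lower bound from \cite{CJ} quoted in Section~\ref{sec:setting}, the time in Theorem~\ref{thm:word} is optimal.

\subsection{Bit complexity}
Circuits cannot look up a table at unit cost. Instead we apply the algorithm to its own short convolutions. This leads to a recurrence of the type that occurs in F\"urer's offline multiplication \cite{Fur}.

\begin{theorem}\label{thm:bit}
Under the assumptions of Theorem~\ref{thm:word}, the sums \eqref{eq:conv} are computed in model \textup{(B)} by a circuit with $N\log^2N\,2^{O(\log^*N)}$ gates.
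\end{theorem}
\begin{proof}
Let $\beta(n)$ be the least size of a circuit that multiplies two $n$-bit integers $x$ and $y$ and has no path from bit $i$ of $x$ to a bit $t<i$ of the product. Put
\[
\beta^*(n)=\max_{2\le k\le n}\frac{\beta(k)}{k\log k}.
\]
An instance of length $k\le2^p$ with $p$-bit entries needs $O(\beta(3kp))$ gates. Indeed, after separating positive and negative parts, we pack $g_0,g_1,\dots$ into $x$ and $\omega_1,\omega_2,\dots$ into $y$, using slots of $3p$ bits. Slot $t$ of $xy$ is then $u_{t+1}$. It therefore suffices to prove $\beta^*(n)=2^{O(\log^*n)}$.

To multiply two $n$-bit integers, write them with digits $g_j$ and $\omega_j$ of $\ell=\lceil\log_2n\rceil$ bits. Digit $t$ of the product is obtained from $u_t$ by adding $\omega_0g_t$ and the carry. The school method does this, in the required order of the bits, with $O(\ell^2)$ gates per digit. The $u_t$ form an instance of length $O(n/\ell)$, which we solve as in Lemma~\ref{lem:round} with $N=n$.

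An offline convolution of length $k=O(n)$ with $O(\ell)$-bit entries needs $O(k\ell\log(k\ell))$ gates, by packing and \cite{HvdH}. The same holds for a discrete Fourier transform to $O(\ell)$ bits, by Bluestein's reduction to a convolution \cite{Blu}. So all the $D_{m,i}$ together cost $O(n\log n)$. Per time step and level, the merges and splits cost $O(\ell\log\ell)$ gates, and the short convolutions cost $O(\ell\log\ell\,\beta^*(C\ell^2))$. There are $O(n/\ell)$ steps and $O(\ell/\log\ell)$ levels. Hence, for large $n$,
\[
\beta^*(n)\le C\bigl(1+\beta^*(C\log^2n)\bigr).
\]
For large $n$, two applications of the map $n\mapsto C\log^2n$ give a value below $\log n$. The recurrence thus has depth $O(\log^*n)$.
\end{proof}

A standard doubling argument removes the assumption that the weights are known in advance.

\begin{corollary}\label{cor:both}
Suppose that $\omega_t$ and $g_t$ are read together, and that $z_t=\sum_{i+j=t}\omega_ig_j$ must be written before the next pair is read. If all entries are integers of modulus at most $N^\gamma$, then $N$ steps take time $O(N\log N)$ in model \textup{(W)} and $N\log^2N\,2^{O(\log^*N)}$ gates in model \textup{(B)}.

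Two $n$-bit integers can be multiplied online, with bit $t$ of the product written before the bits $t+1$ of the factors are read, in time $O(n)$ with words of $\Theta(\log n)$ bits, or with $n\log n\,2^{O(\log^*n)}$ gates.
\end{corollary}
\begin{proof}
For each power of two $k$ consider the pairs $(i,j)$ with $k\le\max(i,j)<2k$. Those with $i<k$ form an instance of length $2k$ that starts at time $k$, when its weights are known, together with the terms $\omega_0g_j$. The same holds for $j<k$ with the roles exchanged. The pairs with $i,j\ge k$ contribute only to $z_t$ with $t\ge2k$, so they can be handled once both blocks have been read. Summing the bounds for single instances over $k$ proves the first statement.

For the second, use digits of $\lceil\log_2n\rceil$ bits, so that $N=O(n/\log n)$. Apply the first statement to the sequences $(\omega_{i+1})$ and $(g_{j+1})$. This gives $z_t-\omega_0g_t-\omega_tg_0$ before the digits number $t$ begin to arrive. The two missing terms and the carry are added bit by bit, at a cost per bit of $O(1)$ word operations or $O(\log n)$ gates.
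\end{proof}

\subsection{A lower bound}
Models (A) and (B) also have lower bounds. The argument is the overlap, or information transfer, method of \cite{PFM,PD,CJ}. We include it because we need a version for approximate computation.

\begin{proposition}\label{prop:lower}
Let $n\le N$ be powers of two and let $\alpha>0$. For $j\le n$ let $\omega_j=\alpha$ if $j$ is a power of two and $\omega_j=0$ otherwise; later weights are arbitrary. An online program in model \textup{(A)} with error less than $\alpha$ for all data in $[-1,1]$ has at least $N(\log_2n-5)/8$ operations. For $\alpha=1$ and $p$-bit integer data, a circuit in model \textup{(B)} has at least $pN(\log_2n-5)/8$ gates.
\end{proposition}
\begin{proof}
Let step $t$ consist of the instructions after the reading of $g_{t-1}$, up to and including the reading of $g_t$. A \emph{use} of a value is its occurrence as an operand or as an output. If a value is created in one step and used in a later one, assign this use to the smallest dyadic interval that contains both steps.

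Consider a dyadic interval $[t,t+2m)$ with $2\le m\le n/2$. Let all data vanish except $g_{t+s}$, $0\le s<m/2$. The only power of two in $(m/2,3m/2)$ is $m$, so
\[
u_{t+m+s}=\alpha g_{t+s},\qquad0\le s<m/2 .
\]
Values created before step $t$ do not depend on these data. The computed outputs in $[t+m,t+2m)$ are therefore determined by the values whose uses are assigned to our interval. These values are continuous functions of the data. Suppose there are fewer than $m/2$ of them. By the Borsuk--Ulam theorem, two opposite points on the boundary of $[-1,1]^{m/2}$ then give the same computed outputs. Some exact output differs by $2\alpha$ at these two points, which contradicts the error bound.

Each of the $\log_2n-1$ values of $m$ thus accounts for at least $N/4$ uses. The total number of uses is at most $N$ plus twice the number of operations, and the first claim follows.

For a circuit, place a gate in step $t$ if $g_t$ is the latest datum with a path to it, and retain only the lowest $p$ bits of each output. These bits determine the $pm/2$ free bits of the data, so at least $pm/2$ uses are assigned to the interval. The rest of the count is the same.
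\end{proof}

With $n=N$ and $p=\ell$ this shows that Theorem~\ref{thm:bit} is sharp up to the factor $2^{O(\log^*N)}$. For $\veps\le N^{-2}$ it shows that the factor $N\log N$ in Theorem~\ref{thm:arith} is necessary.

\section{An application}\label{sec:appl}
We return to the setting of Section~\ref{sec:rk}. The weights of Proposition~\ref{prop:lower} can occur for the trapezoidal rule. Under Assumption~\ref{as:rk}, however, Lemma~\ref{lem:smooth} shows that only polylogarithmically many weights can be rough. The following theorem covers the two-dimensional and damped wave kernels of \cite{BLS}, the front as well as the tail. It equally covers kernels with repeated reflections or trapped waves.

\begin{theorem}\label{thm:cq}
Fix a method satisfying Assumption~\ref{as:rk} and constants $\mu,c\ge0$ and $\gamma>0$. Let $K_h$ satisfy \eqref{eq:K}, and let the stage vectors $\mathbf g_j$ have entries of modulus at most one. The sums $\sum_{j<t}\bW_{t-j}\mathbf g_j$, $t<N$, can be evaluated online with error at most $N^{-\gamma}$, using $O(N/\log^cN)$ evaluations of the symbol $\bW(\zeta)$ and
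\[
O(N\log\log N)\ \text{ operations in model \textup{(W)}},\qquad N(\log\log N)^{1+o(1)}\ \text{ in model \textup{(A)}}.
\]
In model \textup{(W)} the data and the values of the symbol are supplied to $O(\log N)$ bits.

For the backward Euler method and every large power of two $N$, there is a $K_h$ satisfying \eqref{eq:K} for which model \textup{(A)} requires $\Omega(N\log\log N)$ operations.
\end{theorem}
\begin{proof}
Consider one entry $\omega_j$ of the weights. Let $L\in[C_1\ell,2C_1\ell)$ and $m\in[L^{c+2},2L^{c+2})$ be powers of two, and take $n_1=L^2m^{2\nu}$ and $f$ from Lemma~\ref{lem:smooth}. Then $n_1=\ell^{O(1)}$. Every error below is at most $N^{O(1)}e^{-L/2}$ with an exponent independent of $C_1$, so a large $C_1$ gives the required accuracy. In model (W), a fixed number of stages follow one another and each amplifies rounding errors by $N^{O(1)}$. Hence $O(\ell)$ bits suffice.

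\emph{Splitting the weights.} Convolve the unit step at $3n_1/2$ with $2L+1$ normalized box functions of width $4m$. The result $\psi$ vanishes for $t\le n_1$, equals one for $t\ge2n_1$, and satisfies $|\psi^{(i)}|\le(2m)^{-i}$ for $i\le2L$. Put $\Phi=\psi f$. Since $|f^{(i)}|\le C(3m)^{-i}$ on $[0,4N]$, Leibniz' rule and Lemma~\ref{lem:smooth} give
\[
|\Phi^{(2L)}(t)|\le Cm^{-2L}\quad(t\le4N),\qquad\omega_j=(1-\psi(j))\omega_j+\Phi(j)+O(e^{-L})\quad(j\le N).
\]
The first term has at most $2n_1$ non-zero weights. Its convolution costs $O(N\log n_1)=O(N\log\log N)$ by Theorem~\ref{thm:word}. In model (A) it costs $O(Nq(4n_1))=N(\log\log N)^{1+o(1)}$ by \eqref{eq:q}.

\emph{The smooth part.} For $t=a_0m+v$ with $0\le v<m$, let $I_{t,a}=c_{a-a_0}(v/m)$ if $-L<a-a_0\le L$, and $I_{t,a}=0$ otherwise. Two applications of \eqref{eq:interp} show that
\[
\Phi(t-j)=\sum_{a,a'}I_{t,a}\,\Phi((a-a')m)\,I_{j,a'}+O(\Lambda4^{-L}).
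\]
We therefore compute in turn
\[
x_{a'}=\sum_jI_{j,a'}g_j,\qquad y_a=\sum_{a'}\Phi((a-a')m)\,x_{a'},\qquad\sum_aI_{t,a}\,y_a .
\]
The first and the last sum are evaluated in batches of $Lm$ time steps. A batch consists of $m$ convolutions of length $O(L)$, one for each $v$, so the cost is $O(\log L)$ per time step. The middle sum is an instance of length $O(N/m)$, once we remove its first $n_1/m$ weights, which vanish. It costs $O((N/m)\log^2N)=O(N)$. The batch of outputs that starts at time $t$ needs only data $g_j$ with $j<t+O(Lm)-n_1$. These have been read, because $n_1\ge L^2m^2$.

\emph{Computing the weights.} We need $\omega_j$ for $j\le2n_1$, and $\omega_{am}=f(am)+O(e^{-L})$ for $n_1\le am\le2N$. The former are given by the trapezoidal rule for Cauchy's formula with $Ln_1$ nodes on the circle $|\zeta|=e^{-1/n_1}$, at cost $\ell^{O(1)}$.

For the latter choose $\rho=e^{-C_0/N}$ such that $w_j=\rho^j\omega_j$ satisfies $|w_j|\le Ce^{-j/N}$, and put $w_j=0$ for $j<0$. Then $S(\theta)=\sum_jw_je^{-\mi j\theta}$ is an entry of $\bW(\rho e^{-\mi\theta})$, and $|S|\le CN$. Let
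\[
p_l=\frac{\sin(2l/m)}{\pi l}\,e^{-l^2/(2Lm^2)},\qquad\hat p(\theta)=\sum_{l\in\mathbb Z}p_le^{-\mi l\theta},
\]
with $p_0=2/(\pi m)$. By Poisson summation, $\hat p$ is the $2\pi$-periodization of the indicator function of $[-2/m,2/m]$ convolved with a Gaussian density of variance $1/(Lm^2)$. Hence
\[
\hat p(\theta)=O(e^{-L/2})\ \text{ for real }\tfrac3m\le|\theta|\le\pi,\qquad\hat p(\theta)=1+O(e^{-L})\ \text{ for complex }|\theta|\le\tfrac1{2m}.
\]
By Lemma~\ref{lem:smooth}, on $[n_1/2,4N]$ the sequence $w_j$ is, up to $O(e^{-L})$, a superposition of exponentials $e^{j\kappa}$ with $|\kappa|\le1/(2m)$. The terms with $|l|>n_1/2$ are negligible both in $p*w$ and in $\hat p(-\mi\kappa)$. Also $\sum|p_l|\le C\sqrt L$. It follows that, for $n_1\le j\le2N$,
\[
w_j=(p*w)_j+O(\sqrt Le^{-L}),\qquad(p*w)_j=\frac1{2\pi}\int_{-\pi}^{\pi}\hat p(\theta)S(\theta)e^{\mi j\theta}\,d\theta .
\]
Apply the trapezoidal rule with $N'$ nodes, where $N'\in[LN,2LN)$ is a power of two. The aliasing error is $O(\sqrt Le^{-L})$. Omitting the nodes with $|\theta|>3/m$ adds an error $O(Ne^{-L/2})$ and leaves $O(NL/m)$ nodes. At each of them $\hat p$ is, up to $O(e^{-L})$, a difference of two error functions with arguments $O(\sqrt L)$. Their Taylor series take $O(L)$ operations. One FFT of length $N'/m$ then gives all the required $w_{am}$. The cost is $O(NL^2/m)=O(N)$, and the symbol is evaluated $O(NL/m)+\ell^{O(1)}$ times.

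\emph{The lower bound.} For backward Euler, $\bW(\zeta)=K_h(1-\zeta)$. Put $z=1-\zeta$ and $\xi=(1-z)/(1+z)$. Then $\zeta=2\xi/(1+\xi)$, and $\Re z>0$ corresponds to $|\xi|<1$. Let $n$ be the largest power of two with $6^{-n}>N^{-\gamma}$. Let $T(\xi)$ be the Taylor polynomial of degree $n$, in the variable $\xi$, of $\sum_{2^i\le n}\zeta^{2^i}$. On $|\xi|=1/3$ we have $|\zeta|\le1$, so Cauchy's estimates give $|T|\le n3^{n+1}/2\le6^n$ on the unit disc. Thus $K_h(z)=6^{-n}T(\xi)$ satisfies \eqref{eq:K}. Its weights up to index $n$ are those of Proposition~\ref{prop:lower} with $\alpha=6^{-n}$, and $\log_2n=\log_2\log N+O(1)$.
\end{proof}

\section{Appendix}
We prove the classical estimates \eqref{eq:interp} in the crude form that we have used.

\begin{lemma}\label{lem:interp}
Let $0\le v\le1$. Then $|c_k(v)|\le L$ for $-L<k\le L$. For every complex-valued $f\in C^{2L}([-L,L])$,
\[
\Bigl|f(v)-\sum_kc_k(v)f(k)\Bigr|\le4^{-L}\max|f^{(2L)}| .
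\]
\end{lemma}
\begin{proof}
By the symmetry $v\mapsto1-v$, $k\mapsto1-k$ we may assume $k\ge1$. Then
\[
|c_k(v)|=\frac{\prod_{1\le i\le L,\,i\ne k}(i-v)\ \prod_{i=0}^{L-1}(i+v)}{(L-k)!\,(L+k-1)!}\le\frac{L!\,L!}{(L-1)!\,L!}=L .
\]
By the Hermite--Genocchi formula the interpolation error is at most
\[
\frac{\max|f^{(2L)}|}{(2L)!}\prod_{i=1}^L(i-v)(i-1+v).
\]
Since $(i-v)(i-1+v)\le(i-\frac12)^2\le(2i-1)(2i)/4$, the product is at most $4^{-L}(2L)!$.
\end{proof}

\end{document}
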